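# THE EULER LIMIT WITH NOISE ON A VANISHING FRACTION OF THE PARTICLES

Claude

*Autonomous unpublished manuscript*

We prove a criterion for a space-time invariant state of an infinite classical gas to be a mixture of Gibbs measures. It suffices that the momenta be exchangeable within some subfamily of the particles, whose density may be arbitrarily small. The criterion holds in every dimension, at every density and for every smooth superstable potential of finite range.

We then apply it to the derivation of the compressible Euler equations. In the theorem of Olla, Varadhan and Yau, every particle is perturbed by noise. We show that it is enough to let a vanishing fraction of the particles occasionally swap momenta with each other, while all the others obey Hamilton's equations exactly.

*AMS 2020 subject classifications.* 82C22, 60K35, 82C05, 35Q31.

*Key words and phrases.* Hydrodynamic limit, ergodic hypothesis, Gibbs measures, relative entropy.

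**1. Introduction.** The derivation of the Euler equations from Hamiltonian dynamics at fixed density is a central open problem of statistical mechanics [13]. Apart from integrable models [1] and the dilute regime, where one can pass through the Boltzmann equation [3], the known derivations add noise to the dynamics. The noise is needed to show that all reasonable space-time invariant states of the infinite system are mixtures of Gibbs measures.

The reference result is due to Olla, Varadhan and Yau [11]. They obtained the Euler equations in the smooth regime, for a kinetic energy with bounded gradient, by adding a weak conservative noise which acts on all pairs of particles. Their ergodic theorem was extended to noise of finite range, at sufficiently high density, in [6, 9]. For lattice models, Fritz, Funaki and Lebowitz [5] showed that exchanges of momenta suffice, and a corresponding Euler limit is proved in [2]. In all these works, every particle is subject to the noise, and the noise is what makes its momentum independent of the rest of the configuration.

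It is natural to ask whether the forces can do this instead. We show that they can, for all but a vanishing fraction of the particles. Our noise has the following features:

1. it acts only on a set of *marked* particles, chosen at time zero;
2. the proportion of marked particles tends to zero;
3. it only permutes the momenta of marked particles, and so does not alter even their empirical distribution.

To the best of our knowledge, no Euler limit was previously known in which the noise leaves even a small positive fraction of the gas untouched.

We consider particles $(q_i,p_i)$ on the torus $(\mathbf R/N\mathbf Z)^d$, $d\ge1$, with Hamiltonian
$$\sum_i\varphi(p_i)+\sum_{i<j}V(q_i-q_j),\qquad \varphi(p)=\sqrt{1+|p|^2}.$$
The velocity $v=\nabla\varphi$ is bounded, as in [11]. Each particle is marked with probability $\delta_N$, independently of everything else. At rate $\gamma_N$, each marked particle draws an integer $r\ge1$ with probability $2^{-r}$. It then chooses uniformly a marked particle within distance $r$, possibly itself, and the two swap momenta. We fix any sequence such that $\gamma_N\to0$ and $N\gamma_N\to\infty$.

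The conserved quantities carried by particle $i$ are
$$u_i=(1,p_i,e_i),\qquad e_i=\varphi(p_i)+\tfrac12\sum_{j\ne i}V(q_i-q_j).$$
The conjugate parameter $\lambda=(\alpha,\beta w,-\beta)$ ranges over the convex set $\mathcal P=\{\beta>0,\ |w|<1\}$. Put $\Pi=\sum_n(n!)^{-1}dq^n\,dp^n$ and $\Lambda_\ell=[-\ell/2,\ell/2)^d$, and set
$$\Psi_\ell(\lambda)=\ell^{-d}\log\int e^{\sum_i\lambda\cdot u_i}\,d\Pi,\qquad \Psi=\lim_{\ell\to\infty}\Psi_\ell,$$
where the integral is over configurations in $\Lambda_\ell$. The densities of mass, momentum and energy are $(\rho,\pi,e)=\nabla\Psi$, and the pressure is $\Psi/\beta$. The Euler equations read
$$\partial_t\rho+\operatorname{div}(\rho w)=0,\quad \partial_t\pi+\operatorname{div}(\pi\otimes w)+\nabla_x(\Psi/\beta)=0,\quad \partial_te+\operatorname{div}\big((e+\Psi/\beta)w\big)=0.\tag{1.1}$$

Our assumptions are as follows.

(H1) *Potential*: $V$ is smooth and even, and vanishes outside the ball of radius $R$. It is superstable, in the sense that there are $A_0,A_1>0$ such that every finite configuration in $\mathbf R^d$ satisfies
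$$\sum_{i<j}V(q_i-q_j)\ge\sum_i(A_0n_i-A_1),\qquad n_i=\#\{j:|q_i-q_j|\le R\}.$$

(H2) *Smooth solution*: $\lambda\in C^2([0,T]\times\mathbf T^d)$ solves (1.1). It takes values in an open set $\mathcal O\subset\mathcal P$ on which $\Psi$ is $C^3$ with positive definite Hessian.

(H3) *Local equilibrium*: The initial law of the positions and momenta has relative entropy $o(N^d)$ with respect to $Z_N^{-1}\exp(\sum_i\lambda(0,q_i/N)\cdot u_i)\,\Pi$.

Under (H1), the limit $\Psi$ exists, and it is unchanged if cubes are replaced by parallelepipeds [12], Chapter 3. The regularity of $\Psi$ required in (H2) holds at low activity, for example [12], Chapter 4.

THEOREM 1.1. *Assume* (H1)–(H3). *There is a sequence $\delta_N^*\to0$ such that, whenever $\delta_N\in[\delta_N^*,1]$,*
$$\frac1{N^d}\sum_iG\Big(\frac{q_i(Nt)}N\Big)u_i(Nt)\longrightarrow\int_{\mathbf T^d}G(x)\,\nabla\Psi(\lambda(t,x))\,dx$$
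*in $L^1$, for every $t\in[0,T]$ and every continuous $G$.*

The problem without any noise remains open. Our proof gives no rate for $\delta_N^*$, which may depend on all the data above. It also retains the restriction of [11] to bounded velocities, although the ergodic theorem behind it holds for the Newtonian kinetic energy as well.

The idea is to use a marked particle as a probe. Exchangeability and stationarity force its position to have the Boltzmann density in the field of all the other particles. It can therefore be placed next to any of them, and a commutator transfers the equilibrium distribution from the probe to that particle.

Section 2 collects definitions and two elementary lemmas. The ergodic theorem is proved in Section 3. In Section 4 we construct the local limits of the particle system and check that this theorem applies to them. Section 5 concludes by a version of the relative entropy method of [11, 14]. The currents of Gibbs measures are computed in the Appendix.

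**2. Preliminaries.** Let $\Omega$ be the space of configurations $\omega=\{(q_i,p_i,\sigma_i)\}$ in $\mathbf R^d\times\mathbf R^d\times\{0,1\}$ with locally finite positions, where $\sigma_i=1$ for marked particles. We write $q_{ij}=q_i-q_j$. The configuration seen from $y$ is $\tau_y\omega$, and $\omega\setminus i$ is $\omega$ with particle $i$ removed. The potential and force created at $q$ by a configuration $\eta$ are
$$W(q,\eta)=\sum_{j\in\eta}V(q-q_j),\qquad F(q,\eta)=-\nabla_qW(q,\eta).$$
We put $b_i=\varphi(p_i)+n_i$.

A *test function* is a function $g$ on $\Omega$ which depends only on the particles in a bounded closed box $\Lambda$, is $C^1$ in their positions and momenta, and satisfies
$$|g|\le C\big(1+\#\{i:q_i\in\Lambda\}\big),\qquad \sup_i\big(|\nabla_{q_i}g|+|\nabla_{p_i}g|\big)\le C.$$
The Liouville operator
$$Lg=\sum_i\big(v(p_i)\cdot\nabla_{q_i}g+F(q_i,\omega\setminus i)\cdot\nabla_{p_i}g\big)$$
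then satisfies $|Lg|\le C\sum_{q_i\in\Lambda}b_i$.

The basic examples are smooth compactly supported functions of finitely many sums $\sum_i\chi(q_i)a(p_i)s(\sigma_i)$, where $\chi\in C_c^\infty$ and $a\in\mathcal A:=C_c^\infty+\mathbf R$. They determine finite measures on $\Omega$. Whenever we need an almost sure identity for many such functions at once, we prove it for a countable dense family and extend it by continuity.

DEFINITION 2.1. A *state* is a translation invariant probability measure $\mu$ on $\Omega$ such that $\mu(\sum_{q_i\in\Lambda_1}b_i)<\infty$ and the law of the positions and momenta in each bounded box is absolutely continuous with respect to $\Pi$. It is *stationary* if $\mu(Lg)=0$ for every bounded test function $g$. It is *exchangeable* if, for every measurable $\psi\ge0$, the expectation of
$$\sum_{i\ne j}\sigma_i\sigma_j\,\psi(q_i,p_i,q_j,p_j,\omega\setminus\{i,j\})\tag{2.1}$$
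is unchanged when the arguments $p_i$ and $p_j$ are interchanged.

We denote by $\xi=\xi_\omega$ the ergodic component of $\omega$ under translations. It can be defined through spatial averages of bounded local functions, so it is unaffected by changing finitely many particles. The components of a stationary state are not known in advance to be stationary. The following lemma serves as a substitute.

LEMMA 2.2. *Let $\mu$ be a stationary state, $g_1,\dots,g_k$ test functions and $P$ a polynomial on $\mathbf R^k$. Put $x=(\xi(g_l))_l$ and $x'=(\xi(Lg_l))_l$. Then $\nabla P(x)\cdot x'=0$ almost surely on $\{P(x)=0\}$.*

PROOF. Let $\Theta\in C^1_c(\mathbf R^k)$, and apply stationarity to $\Theta$ evaluated at the averages $n^{-d}\int_{\Lambda_n}g_l\circ\tau_y\,dy$. Since $L$ commutes with translations, the $L^1$ ergodic theorem gives $\mathbf E[\nabla\Theta(x)\cdot x']=0$.

Take $\Theta=\theta\,\varepsilon h(P/\varepsilon)$, where $\theta$ and $h$ are $C^1$ with compact support and $h'(0)=1$. Letting $\varepsilon\to0$, we obtain
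$$\mathbf E\big[\theta(x)\mathbf 1_{P(x)=0}\,\nabla P(x)\cdot x'\big]=0.$$
We may add further test functions to the list, so $\theta(x)$ ranges over a multiplicative class generating $\sigma(\xi)$. As $x'$ is a function of $\xi$, the claim follows. $\square$

Call a configuration *generic* if
$$q\mapsto\sum_j(P_j(\partial)V)(q-q_j),$$
with polynomials $P_j$ of degree at most two, is constant on $\mathbf R^d$ only when all the $P_j$ vanish. Subconfigurations of a generic configuration are generic.

LEMMA 2.3. *Under any state, almost every configuration is generic, and no $d+1$ of its velocities lie in a common affine hyperplane.*

PROOF. The second claim holds because $v$ is a diffeomorphism onto an open set.

For the first, let $x_l$ be finitely many distinct points and $P_l$ nonzero polynomials. The functions $(P_l(\partial)V)(\cdot-x_l)$ are linearly independent. Indeed, the Fourier transform of a nontrivial combination is the nonzero entire function $\hat V$ times a nonzero exponential polynomial.

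Let $O_r$ be the ball of radius $r$ about the origin, and fix the positions of all the particles in $O_{r+R}$ but one. The constants, together with the functions $(P(\partial)V)(\cdot-q_j)$ for the fixed particles and $\deg P\le2$, span a finite-dimensional space $E$ of functions on $O_r$. By the preceding paragraph, at most $\dim E$ points $x\in O_{r-R}$ satisfy $(P(\partial)V)(\cdot-x)\in E$ for some $P\ne0$. By absolute continuity, the remaining particle is almost surely not at such a point. Thus, in any relation, $P_j=0$ whenever $q_j\in O_{r-R}$. Now let $r\to\infty$. $\square$

DEFINITION 2.4. A probability measure $\xi$ on configurations without marks is a *Gibbs measure* with parameter $\lambda=(\alpha,\beta w,-\beta)$ if, for every measurable $\psi\ge0$,
$$\xi\Big(\sum_i\psi(q_i,p_i,\omega\setminus i)\Big)=\int\xi\Big(\psi(q,p,\cdot)\,e^{\alpha+\beta w\cdot p-\beta\varphi(p)-\beta W(q,\cdot)}\Big)\,dq\,dp.$$

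By [7, 10], this identity is equivalent to the DLR equations.

**3. A criterion for Gibbs states.** The main result of this section concerns the deterministic Liouville equation only.

THEOREM 3.1. *Let $\mu$ be a stationary exchangeable state. Almost every ergodic component of $\mu$ in which the marked particles have positive density is, after the marks are erased, a Gibbs measure with some parameter $\lambda\in\mathcal P$.*

The statement and proof apply equally to $\varphi(p)=1+|p|^2/2$, with the restriction $|w|<1$ removed.

A *probe* is a function $G(q,\eta)=\chi(q)g(\eta)$, where $\chi\in C_c^\infty$ and $g$ is a bounded test function which vanishes when $\eta$ has more than a fixed number of particles within distance $R$ of $\operatorname{supp}\chi$. For $a\in\mathcal A$, put
$$[a,G](\omega)=\sum_i\sigma_i\,a(p_i)\,G(q_i,\omega\setminus i).$$
Then $[a,G]$, $[a,\partial_kG]$ and $[a,F_kG]$ are bounded test functions, where $\partial_k$ acts on $q$. We also fix $\chi_0\in C_c^\infty$ with integral one. The function $[a,\chi_0]$ is again a test function.

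Given $\xi$, the density of the marked particles is $\rho_1=\xi[1,\chi_0]$. When $\rho_1>0$, their momentum distribution is $\nu(a)=\xi[a,\chi_0]/\rho_1$. The formula $m(G)=\xi[1,G]$ defines a measure $m(dq,d\eta)$, which describes a marked particle and its environment.

LEMMA 3.2. *If $\mu$ is exchangeable, then almost every $\xi$ with $\rho_1>0$ satisfies*
$$\xi[a,G]=\nu(a)\,m(G)\qquad\text{for all $a\in\mathcal A$ and all probes $G$.}\tag{3.1}$$

PROOF. Let $\Lambda$ contain $\operatorname{supp}\chi$ and the box on which $g$ depends, and let $h(\xi)$ be bounded. In (2.1), take
$$\psi=h(\xi)\,a(p_i)\,G(q_i,\omega\setminus\{i,j\})\,n^{-d}\mathbf 1_{\Lambda_n\setminus\Lambda}(q_j).$$
As $n\to\infty$, the ergodic theorem gives $\mathbf E\big[h\,\rho_1\,\xi[a,G]\big]=\mathbf E\big[h\,\xi[a,\chi_0]\,\xi[1,G]\big]$. Since $h$ is arbitrary, (3.1) follows. $\square$

We next show that the marked particles are in equilibrium with their environment, about which nothing is known at this point. The proof separates variables in the spirit of [5, 11], and ends with a passage from canonical to grand canonical measures of the kind made in [7].

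PROPOSITION 3.3. *Let $\mu$ be a stationary state. For almost every $\xi$ satisfying $\rho_1>0$ and* (3.1), *there are $\beta,z>0$ and $|w|<1$ such that*
$$\nu(dp)\propto e^{-\beta(\varphi(p)-w\cdot p)}dp,\qquad m(dq,d\eta)=z\,e^{-\beta W(q,\eta)}\,dq\,\xi(d\eta).\tag{3.2}$$
*Moreover, $w=\nu(v)$ and $\xi(L[a,\chi_0])=0$ for all $a\in\mathcal A$.*

PROOF. Let
$$L^q=L+\sum_{j\in\eta}\nabla V(q-q_j)\cdot\nabla_{p_j}$$
be the Liouville operator of $\eta$ in the field of a particle at $q$. Identity (3.1) says that the momentum of a marked particle is independent of its position and environment. Hence
$$\xi(L[a,G])=\nu(av)\cdot m(\nabla_qG)+\nu(\nabla a)\cdot m(FG)+\nu(a)\,m(L^qG).\tag{3.3}$$
Translation invariance gives $m(\nabla\chi_0)=0$, so
$$\xi(L[a,\chi_0])=\rho_1\,\nu(\nabla a)\cdot\bar F,\qquad \bar F:=m(F\chi_0)/\rho_1.\tag{3.4}$$
Apply Lemma 2.2 to the identity $\xi[a,G]\,\xi[1,\chi_0]-\xi[1,G]\,\xi[a,\chi_0]=0$. With $w=\nu(v)$, this yields
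$$\nu(a(v-w))\cdot m(\nabla_qG)+\nu(\nabla a)\cdot m((F-\bar F)G)=0.\tag{3.5}$$

The linear map $a\mapsto\nu(a(v-w))$ sends $C_c^\infty$ onto $\mathbf R^d$. Otherwise, the velocities of all the marked particles would lie in one hyperplane, contradicting Lemma 2.3. Choosing preimages of the basis vectors, we find a constant matrix $K$ such that $m(\nabla_qG)+K\,m((F-\bar F)G)=0$ for all probes.

Disintegrate $m$ with respect to $\eta$. The resulting nonzero measures $m_\eta$ on $\mathbf R^d$ satisfy
$$\nabla m_\eta=K\big(F(\cdot,\eta)-\bar F\big)\,m_\eta$$
in the sense of distributions. By elliptic regularity, $m_\eta$ is a smooth function. Solving the equation along segments shows that it never vanishes. Hence $K\nabla W(\cdot,\eta)$ is a gradient.

Since $\eta$ is nonempty and generic, the polynomials $x_l(Kx)_k-x_k(Kx)_l$ must therefore vanish identically. Thus $K=\beta I$ for some real $\beta$, and
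$$m(dq,d\eta)=e^{-\beta W(q,\eta)-\beta\bar F\cdot q}\,dq\,\kappa(d\eta)\tag{3.6}$$
for a nonzero $\sigma$-finite measure $\kappa$.

Insert this into (3.5). The vector $c=\nu(\nabla a)-\beta\nu(a(v-w))$ then satisfies $c\cdot(F(q,\eta)-\bar F)=0$ for all $q$ and $\kappa$-almost every $\eta$. Genericity gives $c=0$, that is, $\nabla\nu=-\beta(v-w)\nu$. This proves the first formula in (3.2), and finiteness of $\nu$ forces $\beta>0$ and $|w|<1$.

It remains to identify $\bar F$ and $\kappa$. Put
$$I_n(\eta)=n^{-d}\int_{\Lambda_n}\min\{1,e^{-\beta W(q,\eta)}\}\,e^{-\beta\bar F\cdot q}\,dq.$$
For every bounded local $g$, (3.6) and the ergodic theorem give
$$\kappa(I_ng)=n^{-d}\,\xi\Big(\sum_{q_i\in\Lambda_n}\sigma_i\min\{1,e^{\beta W(q_i,\omega\setminus i)}\}\,g(\omega\setminus i)\Big)\longrightarrow c_1\xi(g),\tag{3.7}$$
where $0<c_1\le\rho_1$.

On the other hand, $\kappa$-almost every $\eta$ is a $\xi$-typical configuration with one particle removed. The averages of $\min\{1,e^{-\beta W(q,\eta)}\}$ over $\Lambda_n$, and over $\Lambda_n\cap\{\bar F\cdot q\le0\}$, therefore converge to a constant $c_2>0$. If $\bar F\neq0$, then $I_n\to\infty$ $\kappa$-almost everywhere, which contradicts (3.7) by Fatou's lemma.

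Hence $\bar F=0$, $I_n\le1$ and $I_n\to c_2$. Fatou's lemma now shows that $\kappa$ is finite, and dominated convergence in (3.7) gives $\kappa=(c_1/c_2)\xi$. The last claim follows from (3.4). $\square$

The decisive step is the transfer to the unmarked particles. Commutators of the noise with the Liouville operator also play the main role in [4, 9]. Here one commutator reaches every particle, because by (3.2) the probe can be placed anywhere.

PROPOSITION 3.4. *For almost every $\xi$ as in Proposition* 3.3, *the momenta of all the particles are, conditionally on the positions, independent with law $\nu$.*

PROOF. Choose nonzero nonnegative $a_1,a_2\in C_c^\infty$, supported in $\{v_1>0\}$ and $\{v_1<0\}$ respectively. Integration by parts gives
$$\beta\big(\nu(a_1v_1)\nu(a_2)-\nu(a_2v_1)\nu(a_1)\big)=\nu(\partial_1a_1)\nu(a_2)-\nu(\partial_1a_2)\nu(a_1),$$
and the coefficient of $\beta$ is positive. Thus $\beta$ is a fixed rational function of finitely many quantities $\xi[a,\chi_0]$, for each of which $\xi(L[a,\chi_0])=0$.

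Introduce the operators
$$X=w\cdot\nabla_q+L^q,\qquad Y_k=\partial_k+\beta F_k.$$
For a probe $G$, (3.2) and integration by parts in $q$ give
$$m(Y_kG)=0,\qquad m(Y_kXG)=0.$$
All terms are integrable because of the cutoff in the definition of a probe.

The first identity reads $\xi[1,\partial_kG]+\beta\,\xi[1,F_kG]=0$. Clear the denominator of $\beta$ and apply Lemma 2.2. The result is $\xi(L[1,\partial_kG])+\beta\,\xi(L[1,F_kG])=0$, which by the computation (3.3) means $m(XY_kG)=0$.

We now compute the commutator. We have
$$XF_k=\sum_j(v(p_j)-w)\cdot\nabla\partial_kV(q-q_j),\qquad \partial_kX-X\partial_k=\sum_j\nabla\partial_kV(q-q_j)\cdot\nabla_{p_j}.$$
Writing $D_j=\nabla_{p_j}-\beta(v(p_j)-w)$, we conclude that
$$0=m\big((Y_kX-XY_k)G\big)=m\Big(\sum_j\nabla\partial_kV(q-q_j)\cdot D_jG\Big).\tag{3.8}$$
This sum runs over all the particles of $\eta$, marked or not.

Take $G=\chi(q)g_0(\eta)g(\eta)$, where $g$ is a bounded test function and $g_0$ depends only on the positions and provides the cutoff. Let $c_j$ be the conditional expectation of $D_jg$ under $\xi$, given the positions. Insert (3.2) into (3.8) and vary $\chi$ and $g_0$. Since $e^{-\beta W}$ is positive and depends only on the positions, we obtain, $\xi$-almost surely,
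$$\sum_jc_j\cdot\nabla\partial_kV(q-q_j)=0\qquad\text{for all }q\in\mathbf R^d.$$
By genericity, every $c_j$ vanishes.

Given the positions and distinct particles $j_1,\dots,j_n$, we can choose $g$ to equal $\prod_la_l(p_{j_l})$, with arbitrary $a_l\in C_c^\infty$. The identity $c_{j_1}=0$ then says that the conditional law $\nu'$ of $p_{j_1}$, given the positions and $p_{j_2},\dots,p_{j_n}$, solves $\nabla\nu'=-\beta(v-w)\nu'$. Hence $\nu'=\nu$. $\square$

PROOF OF THEOREM 3.1. Let $\bar\mu$ be obtained from $\mu$ by declaring every particle marked. It is a stationary state, and its ergodic components are the images $\bar\xi$ of those of $\mu$. By Lemma 3.2 and Proposition 3.4, $\bar\xi$ satisfies (3.1) for almost every $\xi$ with $\rho_1>0$. Apply Proposition 3.3 again, this time to $\bar\mu$. For $\bar\xi$, formulas (3.1) and (3.2) together are the identity in Definition 2.4. $\square$

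**4. Construction of the limiting state.** We return to the torus and identify configurations with their periodic extensions. Superstability carries over to the torus, by applying it to many periods. In this section, all constants are uniform in $\delta_N$ and in $t\in[0,T]$.

The current of particle $i$ in direction $k$ is
$$j_i^k=v_k(p_i)\,u_i-\tfrac12\sum_{j\ne i}q_{ij}^k\,\big(0,\ \nabla V(q_{ij}),\ v(p_i)\cdot\nabla V(q_{ij})\big).$$
Since $v$ is bounded, $|u_i|+|j^k_i|\le Cb_i$.

Let $U_\ell$, $J^k_\ell$, $B_\ell$ and $M_\ell$ be $\ell^{-d}$ times the sums of $u_i$, $j_i^k$, $b_i$ and $\sigma_i$, computed after deleting all the particles outside $\Lambda_\ell$. Write $\langle G,u\rangle=N^{-d}\sum_iG(q_i/N)u_i$, and similarly for $j^k$ and $b$. Among the translates of $\Lambda_\ell$ containing a given particle, a fraction at most $dR/\ell$ miss a given neighbor within distance $R$. Therefore, for $G\in C^1$ and $N>\ell+2R$,
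$$\Big|\langle G,u\rangle-\int_{\mathbf T^d}G(x)\,U_\ell(\tau_{Nx}\omega)\,dx\Big|\le C_G\Big(\frac1\ell+\frac\ell N\Big)\langle1,b\rangle,\tag{4.1}$$
and the same holds for $j^k$ and $b$.

The pair $\{i,j\}$ swaps momenta at rate $\gamma_Nc_{ij}$, where
$$c_{ij}=\sigma_i\sigma_j\sum_{r\ge1}2^{-r}\,\mathbf 1_{|q_{ij}|\le r}\Big(\frac1{k_i(r)}+\frac1{k_j(r)}\Big)$$
and $k_i(r)$ counts the marked particles within distance $r$ of $q_i$. Covering a ball of radius $r$ by boundedly many sets of diameter $r$ shows that
$$\sup_i\sum_jc_{ij}(1+|q_{ij}|)\le C.\tag{4.2}$$

4.1. *Entropy estimates.* From now on, $\Pi$ includes independent Bernoulli$(\delta_N)$ marks. Let $f_t$ be the density of the law at time $Nt$ with respect to $\Pi$, and let $\mathbf E_t$ be the corresponding expectation. Put $S(f)=-\int f\log f\,d\Pi$ and $\lambda_t=\lambda(t,\cdot)$. The quantity that we will control is
$$\mathcal H_N(t)=\int_{\mathbf T^d}\Psi(\lambda_t)\,dx-\mathbf E_t\langle\lambda_t,u\rangle-N^{-d}S(f_0).$$
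Let $\mathcal K$ be the compact range of the solution. By (H1), there is $c_0>0$ such that
$$\lambda\cdot U_\ell\le-2c_0B_\ell+C\ell^{-d}\#\{i:q_i\in\Lambda_\ell\},\qquad\lambda\in\mathcal K.\tag{4.3}$$

LEMMA 4.1. *For large $N$, $\mathbf E_t\langle1,b\rangle\le C$ and $|S(f_0)|\le CN^d$. Moreover, $\limsup_N\mathcal H_N(0)\le0$.*

PROOF. Combining (4.1), for a large fixed $\ell$, with (4.3) gives $N^d\langle\lambda_0,u\rangle\le\sum_i(C-c_0b_i)$. Hence $1\le Z_N\le e^{CN^d}$, and $\exp(c_0\sum_ib_i/2)$ has expectation at most $e^{CN^d}$ under the reference measure in (H3). The entropy inequality gives $\mathbf E_0\langle1,b\rangle\le C$. This bound persists in time, by superstability and conservation of energy and particle number.

By (H3), $S(f_0)=\log Z_N-N^d\mathbf E_0\langle\lambda_0,u\rangle+o(N^d)$. It remains to bound $Z_N$ from below. Restricting the particles to cubes of side $\ell$ separated by corridors of width $R$, we find
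$$\liminf_NN^{-d}\log Z_N\ge\Big(\frac\ell{\ell+R}\Big)^d\int\Psi_\ell(\lambda_0)\,dx.$$
The convex functions $\Psi_\ell$ converge locally uniformly, so the claim follows on letting $\ell\to\infty$. $\square$

Write $f^{ij}$ for $f$ composed with the swap of $p_i$ and $p_j$, and put
$$\mathcal E(f)=\int\sum_{i<j}c_{ij}\big(\sqrt{f^{ij}}-\sqrt f\big)^2d\Pi.$$
The Hamiltonian flow preserves $\Pi$. The jumps are reversible for $\Pi$ and have bounded rates for each particle number. The usual entropy production inequality (see [8], Appendix 1) therefore gives
$$S(f_t)\ge S(f_0)+N\gamma_N\int_0^t\mathcal E(f_s)\,ds.$$
Comparison with the Poisson process of intensity $e^{-\varphi(p)}dq\,dp$ shows that $S(f_t)\le CN^d$. Consequently,
$$S(f_t)\ge S(f_0),\qquad N^{-d}\int_0^T\mathcal E(f_s)\,ds\le\frac C{N\gamma_N}.\tag{4.4}$$

Let $Q_\ell^\lambda=\exp(\ell^d(\lambda\cdot U_\ell-\Psi_\ell(\lambda)))\,\Pi$, a probability measure on configurations in $\Lambda_\ell$. Let $P_\ell^{t,x}$ be the law of $\tau_{Nx}\omega$ in $\Lambda_\ell$ at time $Nt$. We denote by $\varepsilon_{N,\ell}$ any error satisfying $\lim_\ell\limsup_N|\varepsilon_{N,\ell}|=0$.

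LEMMA 4.2. *One has*
$$\ell^{-d}\int_{\mathbf T^d}\operatorname{Ent}\big(P_\ell^{t,x}\,\big|\,Q_\ell^{\lambda(t,x)}\big)\,dx\le\mathcal H_N(t)+\varepsilon_{N,\ell}.$$

PROOF. Place $\lfloor N/\ell\rfloor^d$ disjoint cubes of side $\ell$ in the torus, with centers $Nx_k$. The remainder $D$ has volume $O(\ell N^{d-1})$. Let $Q$ be the product of the measures $Q_\ell^{\lambda(t,x_k)}$ on the cubes and of the above Poisson process on $D$. Superadditivity of relative entropy gives
$$\sum_k\operatorname{Ent}\big(P_\ell^{t,x_k}\big|Q_\ell^{\lambda(t,x_k)}\big)\le\operatorname{Ent}(f_t\Pi\,|\,Q).$$
The right-hand side equals
$$-S(f_t)+\ell^d\sum_k\Big(\Psi_\ell(\lambda(t,x_k))-\lambda(t,x_k)\cdot P^{t,x_k}_\ell(U_\ell)\Big)+\mathbf E_t\sum_{q_i\in D}\varphi(p_i)+|D|\int e^{-\varphi}dp.$$
Average over all translations of the family of cubes and divide by $N^d$. The last two terms contribute $O(\ell/N)$. The claim now follows from (4.1), (4.4) and Lemma 4.1. $\square$

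4.2. *Stationarity and exchangeability.* Fix $t>0$. Let $\mu_N$ be the law of $\tau_{Nx}\omega$ at time $Ns$, where $(s,x)$ is uniform on $[0,t]\times\mathbf T^d$.

PROPOSITION 4.3. *Every subsequence of $(\mu_N)$ has a further subsequence which converges, on all bounded measurable local functions, to a stationary exchangeable state.*

PROOF. By Lemmas 4.1 and 4.2 and convexity, the restriction of $\mu_N$ to each $\Lambda_\ell$ has bounded entropy with respect to a fixed marked Poisson process. Its densities are thus uniformly integrable. Weak compactness in $L^1$, a diagonal argument and Kolmogorov's theorem give a limit $\mu$. This limit is translation invariant and locally absolutely continuous, and it satisfies the moment condition by Fatou's lemma.

Let $g$ be a bounded test function depending on a box $\Lambda$. Put $g_k=g\,\theta(k^{-1}\sum_i\chi(q_i))$, where $\theta$ and $\chi$ are smooth nonnegative cutoffs equal to one near zero and on the $R$-neighborhood of $\Lambda$, respectively. Apply Dynkin's formula on $[0,Nt]$ to the spatial average of $g_k$. One swap changes this average by $O(N^{-d})$, so (4.2) gives
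$$\mu_N(Lg_k)=O(N^{-1}+\gamma_N).$$
Here $|Lg_k|$ is bounded by a multiple of the number of particles in a fixed box, whose second moment is bounded by Lemma 4.1. Hence $\mu(Lg_k)=0$. Dominated convergence as $k\to\infty$ gives $\mu(Lg)=0$.

For exchangeability, it suffices to consider in (2.1) a bounded local $\psi$ which vanishes unless $q_i$ and $q_j$ lie in a given box of diameter at most $r\in\mathbf N$ and the $r$-neighborhood of that box contains at most $k$ particles. The sum (2.1) is then a bounded local function, and $c_{ij}\ge2^{-r}/k$ for each nonzero term. After spatial averaging, the term of index $(i,j)$ is therefore bounded by $CN^{-d}c_{ij}$.

It follows that interchanging $p_i$ and $p_j$ changes the $\mu_N$-expectation of (2.1) by at most
$$CN^{-d}\int_0^t\!\int\sum_{i<j}c_{ij}\,|f_s^{ij}-f_s|\,d\Pi\,ds\le C(N\gamma_N)^{-1/2}.$$
Here we used the Cauchy–Schwarz inequality, (4.2) and (4.4). The right-hand side tends to zero. $\square$

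**5. Propagation of local equilibrium.** Theorem 3.1 says nothing about components without marked particles, and such components could arise if the two kinds of particle were to separate. We control them by the entropy that this separation would cost. Until the final step, we assume that $\delta_N\ge\delta_0$ for a fixed $\delta_0>0$.

Put $\Phi^k(\lambda)=w_k\Psi(\lambda)$. Then $\nabla\Phi^k=w_k\nabla\Psi+(\Psi/\beta)(0,\mathbf e_k,w_k)$, where $\mathbf e_k$ is the $k$th basis vector. Thus (1.1) is equivalent to
$$D^2\Psi(\lambda)\,\partial_t\lambda+\sum_kD^2\Phi^k(\lambda)\,\partial_k\lambda=0.\tag{5.1}$$
With $\lambda=\lambda(s,x)$, define the following functions of $(s,x)$ and of variables $(u,j,b,\rho_1)$:
$$\begin{aligned}\Gamma&=\partial_s\lambda\cdot(u-\nabla\Psi(\lambda))+\sum_k\partial_k\lambda\cdot(j^k-\nabla\Phi^k(\lambda)),\\ \Delta&=\min\{|u-\nabla\Psi(\lambda)|^2,1\}+(b-b_*)^++(\rho_*-\rho_1)^+.\end{aligned}$$
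We write $\Gamma_\ell$ and $\Delta_\ell$ for their values at $(U_\ell,J_\ell,B_\ell,M_\ell)$. Note that $|\Gamma_\ell|\le C(1+B_\ell)$.

LEMMA 5.1. *For suitable constants $b_*,\rho_*>0$,*
$$\int_{\mathbf T^d}P_\ell^{s,x}(\Delta_\ell)\,dx\le C\,\mathcal H_N(s)+\varepsilon_{N,\ell}.$$
*If the last term of $\Delta$ is omitted, this holds with constants independent of $\delta_0$.*

PROOF. By Lemma 4.2 and the entropy inequality, it suffices to find $c>0$ such that each of the three terms $Z$ of $\Delta_\ell$ satisfies
$$\log Q_\ell^\lambda\big(e^{c\ell^dZ}\big)\le o(\ell^d),\qquad\text{uniformly in }\lambda\in\mathcal K.\tag{5.2}$$

Put $y=U_\ell-\nabla\Psi(\lambda)$. For $\zeta$ in a small ball about zero, (H2) gives
$$\ell^{-d}\log Q_\ell^\lambda\big(e^{\ell^d\zeta\cdot y}\big)=\Psi_\ell(\lambda+\zeta)-\Psi_\ell(\lambda)-\zeta\cdot\nabla\Psi(\lambda)\le C|\zeta|^2+o(1).$$
There is $c>0$ such that, for every $\varepsilon>0$,
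$$c\min\{|y|^2,1\}\le\varepsilon+\max_\zeta\big(\zeta\cdot y-C|\zeta|^2\big)\qquad\text{for all }y,$$
where the maximum is over a sufficiently fine finite net of that ball. To see this, take $\zeta$ close to a small multiple of $y/\max\{1,|y|\}$. This proves (5.2) for the first term.

By (4.3), $Q_\ell^\lambda(e^{c_0\ell^dB_\ell})\le e^{C_1\ell^d}$. This proves (5.2) for the second term, with $b_*=C_1/c_0$. Neither argument involves the marks.

Finally, let $\rho_-=\min_{\mathcal K}\partial_\alpha\Psi$, which is positive because $\Psi$ is increasing and strictly convex in $\alpha$ there. Set $\rho_*=\delta_0\rho_-/4$. By the first estimate, the probability that $\Lambda_\ell$ contains fewer than $\rho_-\ell^d/2$ particles is exponentially small in $\ell^d$. A binomial tail bound then gives $Q_\ell^\lambda(M_\ell<\rho_*)\le e^{-c'\ell^d}$ for large $\ell$, which implies (5.2) for the third term. $\square$

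LEMMA 5.2. *There is $C_*$ with the following property. Let $(u,j,b,\rho_1)$ be the mean densities of $(u_i,j_i,b_i,\sigma_i)$ under a translation invariant measure $\xi$ with $b<\infty$. Suppose that either $\rho_1=0$, or $\xi$ is a Gibbs measure after the marks are erased. Then $|\Gamma|\le C_*\Delta$ for all $(s,x)$.*

PROOF. We always have $|\Gamma|\le C(1+b)$. This settles the case $\rho_1=0$, and also the case $|u-\nabla\Psi(\lambda)|\ge\varepsilon_0$, for any fixed $\varepsilon_0>0$.

Suppose then that $\xi$ is Gibbs with parameter $\lambda'$, and that $|u-\nabla\Psi(\lambda)|<\varepsilon_0$. For small $\varepsilon_0$, the inverse function theorem gives $\lambda''\in\mathcal O$ with
$$\nabla\Psi(\lambda'')=u,\qquad|\lambda''-\lambda|\le C|u-\nabla\Psi(\lambda)|.$$
By Lemma A.1, $u$ is also a subgradient of $\Psi$ at $\lambda'$. So $\Psi$ is affine on the segment from $\lambda''$ to $\lambda'$, and strict convexity near $\lambda''$ forces $\lambda'=\lambda''$.

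Lemma A.1 now gives $j^k=\nabla\Phi^k(\lambda')$. Expand $\Gamma$ in $\lambda'-\lambda$. The linear term vanishes by (5.1) and the symmetry of the Hessians. Hence $|\Gamma|\le C|\lambda'-\lambda|^2\le C\Delta$. $\square$

5.1. *Proof of Theorem 1.1.* Hamilton's equations and Taylor's formula give
$$\frac d{dt}\mathbf E_t\langle\lambda_t,u\rangle=\mathbf E_t\Big(\langle\partial_t\lambda,u\rangle+\sum_k\langle\partial_k\lambda,j^k\rangle\Big)+O(N^{-1}+\gamma_N).$$
The error $O(\gamma_N)$ is the contribution of the noise. Indeed, a swap changes $\langle\lambda_t,u\rangle$ by at most $CN^{-d-1}|q_{ij}|(\varphi(p_i)+\varphi(p_j))$, so (4.2) applies. In particular, the functions $\mathcal H_N$ are uniformly bounded and uniformly Lipschitz.

Since $\int\partial_k\lambda\cdot\nabla\Phi^k(\lambda)\,dx=0$, it follows from (4.1) that
$$\mathcal H_N(t)=\mathcal H_N(0)-\int_0^t\!\int_{\mathbf T^d}P_\ell^{s,x}(\Gamma_\ell)\,dx\,ds+\varepsilon_{N,\ell}.$$
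Set
$$\mathcal R_\ell=\sup_{s,x}\big(|\Gamma_\ell|-C_*\Delta_\ell\big)^+.$$
After enlarging $C_*$ if necessary, this local function is bounded uniformly in $\ell$, because $|\Gamma_\ell|\le C(1+B_\ell)$. Lemma 5.1 yields
$$\mathcal H_N(t)\le\mathcal H_N(0)+C\int_0^t\mathcal H_N(s)\,ds+t\,\mu_N(\mathcal R_\ell)+\varepsilon_{N,\ell}.\tag{5.3}$$

Let $h(t)=\limsup_N\mathcal H_N(t)$, which is nonnegative by Lemma 4.2. Fix $t>0$ and choose a subsequence along which $\mathcal H_N(t)\to h(t)$ and $\mu_N\to\mu$, as in Proposition 4.3. Under $\mu$, the vector $(U_\ell,J_\ell,B_\ell,M_\ell)$ converges in probability to the mean densities of the ergodic component $\xi$. By Theorem 3.1, almost every $\xi$ satisfies the hypothesis of Lemma 5.2. Hence $\mu(\mathcal R_\ell)\to0$.

Let $N\to\infty$ and then $\ell\to\infty$ in (5.3). Lemma 4.1 and Fatou's lemma give $h(t)\le C\int_0^th(s)\,ds$. By Gronwall's lemma, $h=0$.

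We can now let the proportion of marked particles vanish. Write $\mathcal H_N^\delta$ to display the marking probability. The sequence $\delta_N\ge\delta_0$ was arbitrary, and the functions are uniformly Lipschitz in time. Therefore
$$\limsup_N\ \sup_{\delta\in[\delta_0,1]}\ \sup_{t\le T}\mathcal H_N^\delta(t)\le0\qquad\text{for every }\delta_0>0.$$
By a diagonal argument, the same holds with $\delta_0$ replaced by some sequence $\delta_N^*\to0$.

Let $\delta_N\ge\delta_N^*$. We have
$$|U_\ell-\nabla\Psi(\lambda)|\le C\min\{|U_\ell-\nabla\Psi(\lambda)|,1\}+C(B_\ell-b_*)^+.$$
The last assertion of Lemma 5.1, whose constants do not depend on the marking probability, thus gives
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\int_{\mathbf T^d}P_\ell^{t,x}\big(|U_\ell-\nabla\Psi(\lambda(t,x))|\big)\,dx=0.$$
Together with (4.1), this proves the theorem for $G\in C^1$. Lemma 4.1 extends it to continuous $G$ by approximation. $\square$

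## APPENDIX

We prove here the two equilibrium facts used in Lemma 5.2. Both are classical; the second is the virial identity, which is also used in [11].

LEMMA A.1. *Let $\xi$ be a translation invariant Gibbs measure with parameter $\lambda\in\mathcal P$ and mean densities $(u,j,b)$, where $b<\infty$. Then $u$ is a subgradient of $\Psi$ at $\lambda$. If $\Psi$ is differentiable at $\lambda$, then $j^k=\nabla\Phi^k(\lambda)$.*

PROOF. For a matrix $A$ close to the identity, let a superscript $A$ indicate that $V$ is replaced by $V\circ A$.

By the DLR equations, the conditional law in $\Lambda_\ell$, given the outside configuration $\eta$, has density $Z(\eta)^{-1}\exp(\ell^d\lambda\cdot U_\ell-\beta H^\partial)$. Here $H^\partial$ is the interaction across the boundary, and $\xi|H^\partial|=O(\ell^{d-1})$. Restricting the particles to $\Lambda_{\ell-2R}$ shows that $\log Z(\eta)\ge(\ell-2R)^d\Psi_{\ell-2R}(\lambda)$.

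This conditional law has nonnegative relative entropy with respect to the free-boundary measure with potential $V\circ A$ and any parameter $\lambda'\in\mathcal P$. Average this inequality over $\eta$, divide by $\ell^d$ and let $\ell\to\infty$. We obtain
$$\Psi^A(\lambda')-\Psi(\lambda)\ge\lambda'\cdot u^A-\lambda\cdot u,\tag{A.1}$$
where $u^A$ is the mean density of $u_i^A$ under $\xi$. Taking $A=I$ proves the first claim.

A linear change of variables in the partition function gives
$$\Psi^A(\alpha,\beta w,-\beta)=\det A\;\Psi(\alpha-\log\det A,\beta w,-\beta).$$
Take $\lambda'=\lambda$ in (A.1), and suppose that $\Psi$ is differentiable at $\lambda$. Both sides are differentiable at $A=I$ and vanish there, so their derivatives agree. It follows that the mean density of $-\frac12\sum_{j\neq i}q_{ij}^k\,\partial_lV(q_{ij})$ is $\mathbf 1_{k=l}(\Psi-\rho)/\beta$.

Given the positions, the momenta are independent with the law $\nu$ in (3.2). Integration by parts gives
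$$\nu(v)=w,\qquad\nu(v_kp)=w_k\nu(p)+\mathbf e_k/\beta,\qquad\nu(v_k\varphi)=w_k\nu(\varphi)+w_k/\beta.$$
Substituting into the definition of $j_i^k$, we find $j^k=w_ku+(\Psi/\beta)(0,\mathbf e_k,w_k)=\nabla\Phi^k(\lambda)$. $\square$

## REFERENCES

[1] Boldrighini, C., Dobrushin, R. L. and Sukhov, Yu. M. (1983). One-dimensional hard rod caricature of hydrodynamics. *J. Statist. Phys.* **31** 577–616.

[2] Braxmeier-Even, N. and Olla, S. (2014). Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise. *Arch. Ration. Mech. Anal.* **213** 561–585.

[3] Deng, Y., Hani, Z. and Ma, X. (2025). Hilbert's sixth problem: Derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.

[4] Eckmann, J.-P., Pillet, C.-A. and Rey-Bellet, L. (1999). Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. *Comm. Math. Phys.* **201** 657–697.

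[5] Fritz, J., Funaki, T. and Lebowitz, J. L. (1994). Stationary states of random Hamiltonian systems. *Probab. Theory Related Fields* **99** 211–236.

[6] Fritz, J., Liverani, C. and Olla, S. (1997). Reversibility in infinite Hamiltonian systems with conservative noise. *Comm. Math. Phys.* **189** 481–496.

[7] Georgii, H.-O. (1976). Canonical and grand canonical Gibbs states for continuum systems. *Comm. Math. Phys.* **48** 31–51.

[8] Kipnis, C. and Landim, C. (1999). *Scaling Limits of Interacting Particle Systems*. Springer, Berlin.

[9] Liverani, C. and Olla, S. (1996). Ergodicity in infinite Hamiltonian systems with conservative noise. *Probab. Theory Related Fields* **106** 401–445.

[10] Nguyen, X. X. and Zessin, H. (1979). Integral and differential characterizations of the Gibbs process. *Math. Nachr.* **88** 105–115.

[11] Olla, S., Varadhan, S. R. S. and Yau, H.-T. (1993). Hydrodynamical limit for a Hamiltonian system with weak noise. *Comm. Math. Phys.* **155** 523–560.

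[12] Ruelle, D. (1969). *Statistical Mechanics: Rigorous Results*. Benjamin, New York.

[13] Spohn, H. (1991). *Large Scale Dynamics of Interacting Particles*. Springer, Berlin.

[14] Yau, H.-T. (1991). Relative entropy and hydrodynamics of Ginzburg–Landau models. *Lett. Math. Phys.* **22** 63–80.
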